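\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\Merg}{\mathcal M_{\mathrm{erg}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\vep}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimP}{\dim_{\mathrm P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
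\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Convex duality and the multifractal formalism]{Convex duality and the multifractal formalism for self-conformal measures with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Pressure function; Variational principle; Equilibrium state; Self-conformal measure; $L^q$-spectrum; Multifractal formalism; Phase transition; Bernoulli convolution}
\subjclass[2020]{Primary: 28A80, 37C45, 37D35; Secondary: 26A51, 28A78}

\begin{document}

\begin{abstract}
We attach a family of pressure functions to every conformal iterated function system, identify their Legendre-Fenchel transforms and realize the resulting abstract equilibrium states by measures with prescribed scaling. We deduce that every self-conformal measure obeys the multifractal formalism on the whole range of local dimensions corresponding to $0<q<1$, with no separation condition and no differentiability assumption on the $L^q$-spectrum. The analogous statement for $q>1$ is false: it fails on an interval of local dimensions for almost every biased Bernoulli convolution in an open set of parameters.
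\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{\emph{\textbf{Classical multifractal formalism}}}

Multifractal analysis sorts the points in the support of a measure according to the rate at which the mass of small balls decays. Given a compactly supported probability measure $\mu$ on $\R^d$, one would like to know the dimension of the level sets
$$E(\alpha)=\Big\{x\in\operatorname{supp}\mu \colon\ \lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\alpha\Big\}.$$
In the eighties, Frisch and Parisi \cite{FP} and Halsey et al \cite{HJKPS} predicted that it can be read from a free energy. Let $\cQ_t$ be the grid of half-open cubes of side $e^{-t}$. The \emph{$L^q$-spectrum} of $\mu$ and its Legendre transform are
$$\tau(q)=\liminf_{t\to+\infty}\,-\frac1t\log\sum_{Q\in\cQ_t}\mu(Q)^q\quad(q>0),\qquad \tau^*(\alpha)=\inf_{q>0}\big\{q\alpha-\tau(q)\big\}.$$
The function $\tau$ is concave, and its slopes range from $\tau'(+\infty)=\lim_{q\to+\infty}\tau(q)/q$ to $\tau'(0^+)$. For $\alpha$ in this range, the \emph{multifractal formalism} is said to hold at $\alpha$ if $E(\alpha)\neq\emptyset$ and $\dimH E(\alpha)=\tau^*(\alpha)$. The inequality $\dimH E(\alpha)\leq\tau^*(\alpha)$ is valid for every measure, so the issue is the lower bound.

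The basic test cases are the \emph{self-conformal measures}, which solve $\mu=\sum_i p_i\,(f_i)_*\mu$ for finitely many conformal contractions $f_i$ and positive weights $p_i$. They are called \emph{self-similar} if the $f_i$ are similarities. Under the strong separation or the open set condition the formalism is a theorem \cite{CM,AP,Pa}, and the lower bound comes from a Gibbs measure carried by $E(\alpha)$.

\subsubsection*{\emph{\textbf{Overlaps and phase transitions}}}

Much less is known when the pieces of the attractor overlap, as they do for Bernoulli convolutions. The part of the formalism which corresponds to negative $q$, and which we do not discuss, may break down \cite{HL,Te}. For positive $q$, Lau and Ngai \cite{LN} proved the formalism at $\alpha=\tau'(q)$ when this derivative exists and a weak separation condition holds, and Feng and Lau \cite{FL} dropped the differentiability. Feng extended these results to an asymptotic form of weak separation, which covers Salem parameters \cite{Fe07,Fe12}. Barral and Feng \cite{BF21} treated the range $0<q\leq 1$ for self-similar systems that are dimensional regular, a hypothesis which prescribes the dimension of the self-similar measures of the system and which, on the line, follows from exponential separation by Hochman's theorem \cite{Ho}. All these works bear on the following question.

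\medskip
\noindent\emph{Does every self-conformal measure obey the multifractal formalism at every $\alpha\in[\tau'(+\infty),\tau'(0^+)]$?}
\medskip

To our knowledge, the best answer free of hypotheses on the overlaps is Feng's theorem \cite{Fe07}: the formalism holds at $\alpha=\tau'(q)$ provided that $q\geq1$ and $\tau$ is differentiable at $q$. This leaves out the entire range $0<q<1$. It also leaves out the intervals $[\tau'(q^+),\tau'(q^-)]$ created by phase transitions, which do occur for $q>1$, as one sees from Shmerkin's formula for the $L^q$-spectrum \cite{Sh} (cf. \cite{BF21}).

\subsubsection*{\emph{\textbf{Duality in place of Gibbs measures}}}

For $0<q<1$ no Gibbs measure is at hand. Moreover, the natural entropy involves the dimension of projected measures, for which upper semi-continuity is not available, so that equilibrium states might not exist. Bi\'s, Carvalho, Mendes and Varandas \cite{BCMV} proposed a way around obstacles of this kind. One starts from a convex pressure function and takes its Legendre-Fenchel transform as the entropy. Every tangent functional then becomes an equilibrium state, and a separation argument identifies the new entropy with the upper semi-continuous concave envelope of the old one. We use this idea for the dual entropy in Theorems~\ref{thm:vp} and~\ref{thm:realization}(a).

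An abstract equilibrium state does not by itself bound the dimension of any set, and our lower bound rests on two steps. The first is to realize each value of the envelope by a measure, in general not invariant. We do so by concatenating long blocks, a technique that is familiar from \cite{FFW,FO,FL}. The second is to control the overlaps. Cylinders which fall in the same cube at one scale may drift apart at finer scales, and separation conditions are usually invoked to prevent this. We let them drift. If the drift raises the dimension of our measure by $x\geq0$, then it raises the local dimension of $\mu$ by at most $x$, and the supporting line of slope $q$ gives $x\leq qx$. When $q<1$ this forces $x=0$.

\subsubsection*{\emph{\textbf{Contributions of this paper}}}

We answer the question above. The answer is affirmative on the whole interval $[\tau'(1^-),\tau'(0^+)]$, whatever the overlaps and the phase transitions, and even for $C^1$ systems and projections of weak Gibbs measures (Theorem~\ref{thm:formalism}). It is negative beyond this interval: the formalism may fail across a phase transition at some $q>1$, already for biased Bernoulli convolutions (Theorem~\ref{thm:failure}). Along the way we obtain a variational principle for overlapping systems (Theorem~\ref{thm:vp}) and a geometric interpretation of the dual entropy (Theorem~\ref{thm:realization} and Corollary~\ref{cor:generic}). We also show that homogeneous self-similar measures have no phase transition at $q=1$ (Theorem~\ref{thm:one}).

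\section{Main results}

\subsection{Pressure functions for overlapping systems}

Let $A$ be a finite alphabet and $\sigma$ be the shift on $\Sigma=A^\N$. We write $[w]$ for the cylinder of a finite word $w$, $\omega|n$ for the first $n$ symbols of $\omega\in\Sigma$, and $S_n\varphi=\sum_{j<n}\varphi\circ\sigma^j$. Let $(f_i)_{i\in A}$ be injective contractions of a compact set $K\subset\R^d$ such that $K=\bigcup_i f_i(K)$. For $w=i_1\cdots i_n$ put $f_w=f_{i_1}\circ\dots\circ f_{i_n}$ and $K_w=f_w(K)$, and let $\pi\colon\Sigma\to K$ be the coding map, so that $\pi[w]=K_w$.

\begin{definition}
The system $(f_i)_{i\in A}$ is \emph{weakly conformal} if there are a continuous $\chi\colon\Sigma\to(0,+\infty)$ and real numbers $\vep_n\to0$ such that
$$\Big|\log\frac{|f_{\omega|n}(x)-f_{\omega|n}(y)|}{|x-y|}+S_n\chi(\omega)\Big|\leq n\,\vep_n\qquad\forall\,n\in\N\quad\forall\,\omega\in\Sigma\quad\forall\,x\neq y\in K.$$
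\end{definition}

Every $C^1$ conformal system has this property, with $\chi(\omega)=-\log\|Df_{\omega_1}(\pi\sigma\omega)\|$ (cf. \cite{FHu}). Indeed, the quotient $|f_i(x)-f_i(y)|/|x-y|$ is bounded away from zero on $K$, and it is uniformly close to $\|Df_i(x)\|$ when $x$ and $y$ are close. Weak conformality is our standing assumption, and \emph{no separation condition is imposed anywhere}.

For $t\geq1$, let $W_t$ be the set of words $w$ such that $\min_{[w]}S_{|w|}\chi\geq t$ and no proper prefix of $w$ has this property. Their cylinders partition $\Sigma$. Given a word $w$ and $\varphi\in C(\Sigma)$, set
$$\bar w=www\cdots,\qquad x_w=\pi(\bar w),\qquad \varphi(w)=S_{|w|}\varphi(\bar w),$$
and for $Q\in\cQ_t$ let $W_t(Q)=\{w\in W_t\colon x_w\in Q\}$. For $0<q\leq1$ we define
\begin{equation}\label{eq:pressure}
Z_t(q,\varphi)=\sum_{Q\in\cQ_t}\Big(\sum_{w\in W_t(Q)}e^{\varphi(w)/q}\Big)^q,\qquad P_q(\varphi)=\limsup_{t\to+\infty}\frac1t\log Z_t(q,\varphi).
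\end{equation}
For $q=0$ the term of $Q$ is replaced by $\max_{w\in W_t(Q)}e^{\varphi(w)}$, or by zero if $W_t(Q)$ is empty. These sums are modeled on the weighted pressure of a factor map \cite{BF12,FHg}, although $\pi$ is not a factor map. The function $\varphi\mapsto P_q(\varphi\chi)$ is monotone, translation invariant and convex, so it is a pressure function in the sense of \cite{BCMV}.

Let $\cM$ be the set of finite $\sigma$-invariant Borel measures $\nu$ with $\int\chi\,d\nu=1$. It is convex and weak$^*$ compact, and the set $\Merg$ of its extreme points consists of those $\nu$ for which $\hat\nu=\nu/\nu(\Sigma)$ is ergodic. For $\nu\in\Merg$, let $h(\nu)=\nu(\Sigma)\,h_{\hat\nu}(\sigma)$ be the quotient of the entropy by the Lyapunov exponent, and let $\dim\pi\nu$ be the essential infimum of the lower local dimension of $\pi_*\hat\nu$. We consider two entropies:
\begin{align*}
h_q(\nu)&=(1-q)\dim\pi\nu+q\,h(\nu)&&\forall\,\nu\in\Merg,\\
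\fh_q(\nu)&=\inf_{\varphi\,\in\, C(\Sigma)}\Big\{P_q(\varphi)-\int\varphi\,d\nu\Big\}&&\forall\,\nu\in\cM.
\end{align*}

\begin{maintheorem}\label{thm:vp}
For every $q\in[0,1]$ and $\varphi\in C(\Sigma)$,
\begin{equation}\label{eq:vp}
P_q(\varphi)=\sup_{\nu\,\in\,\Merg}\Big\{h_q(\nu)+\int\varphi\,d\nu\Big\}=\max_{\nu\,\in\,\cM}\Big\{\fh_q(\nu)+\int\varphi\,d\nu\Big\}.
\end{equation}
Moreover, $\fh_q$ is the least upper semi-continuous concave function $\cM\to\R$ which bounds $h_q$ from above on $\Merg$.
\end{maintheorem}

When $q=1$ the overlaps play no role. When $q=0$ and $\varphi=0$ one recovers the variational principle for the dimension of $K$ due to Feng and Hu \cite{FHu}. The last assertion is the counterpart of the description of the dual of the topological pressure in \cite{BCMV}. We neither claim nor need that $\fh_q$ is affine (see the correction to \cite{BCMV}).

\subsection{Realization of the equilibrium states}

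The next result splits the dual entropy into a dimension $s$ and an exponent $u$ which counts cylinders lying on top of each other, and it provides a measure that displays both.

\begin{maintheorem}\label{thm:realization}
There is a compact convex set $\cC\subset[0,+\infty)^2\times\cM$ with the following properties.
\begin{enumerate}
\item[(a)] For every $q\in[0,1]$ and $\nu\in\cM$, one has $\fh_q(\nu)=\max\{s+qu\colon(s,u,\nu)\in\cC\}$.
\item[(b)] For every $(s,u,\nu)\in\cC$ there is a probability measure $m$, carried by a compact set $Y\subset\Sigma$, such that
\begin{align}
\sup_{x\,\in\,\R^d}\pi_*m\big(B(x,e^{-t})\big)&\leq e^{-st+o(t)},\label{eq:R1}\\
\max_{w\,\in\, W_t}m[w]&\leq e^{-(s+u)t+o(t)}\label{eq:R2}
\end{align}
as $t\to+\infty$ and, for each $\varphi\in C(\Sigma)$,
\begin{equation}\label{eq:R3}
\frac{S_n\varphi}{S_n\chi}\ \longrightarrow\ \int\varphi\,d\nu\quad\text{uniformly on }Y.
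\end{equation}
\end{enumerate}
\end{maintheorem}

A first consequence is a version for overlapping systems of Bowen's theorem on generic points \cite{Bo}. Let $G_\nu\subset\Sigma$ be the set of points that are generic for $\hat\nu$, and let $\dimP$ denote the packing dimension.

\begin{maincorollary}\label{cor:generic}
For every $\nu\in\cM$, one has $\dimH\pi(G_\nu)=\dimP\pi(G_\nu)=\fh_0(\nu)$.
\end{maincorollary}

\subsection{Multifractal formalism without separation}

A probability measure $\eta$ on $\Sigma$ is a \emph{weak Gibbs measure} for $\psi\in C(\Sigma)$ if
$$\sup_{\omega\,\in\,\Sigma}\big|\log\eta[\omega|n]-S_n\psi(\omega)\big|=o(n).$$
If $\eta$ is the Bernoulli measure with weights $(p_i)$, one takes $\psi(\omega)=\log p_{\omega_1}$, and $\pi_*\eta$ is the self-conformal measure with these weights. The following is our main result.

\begin{maintheorem}\label{thm:formalism}
Let $\mu=\pi_*\eta$, where $\eta$ is a weak Gibbs measure for $\psi\in C(\Sigma)$. Then $\tau'(0^+)$ is finite and, for every $\alpha\in[\tau'(1^-),\tau'(0^+)]$, the set $E(\alpha)$ is non-empty and
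$$\dimH E(\alpha)=\dimP E(\alpha)=\tau^*(\alpha).$$
At $\alpha=\tau'(0^+)$ this common value is $\dimH K$. In addition,
\begin{equation}\label{eq:tau-vp}
\tau(q)=-\sup_{\nu\,\in\,\Merg}\Big\{(1-q)\dim\pi\nu+q\Big(h(\nu)+\int\psi\,d\nu\Big)\Big\}\qquad\forall\,q\in(0,1].
\end{equation}
\end{maintheorem}

For $0<q<1$ this removes the weak separation conditions of \cite{LN,FL,Fe07,Fe12} and the dimensional regularity of \cite{BF21}. Together with Feng's theorem for $q\geq1$, quoted in the Introduction, it gives at once:

\begin{maincorollary}
Let $\mu$ be a self-conformal measure of a system whose maps have H\"older continuous derivatives. Then the multifractal formalism holds at $\tau'(q)$ for every $q>0$ at which $\tau$ is differentiable.
\end{maincorollary}

\subsection{Phase transitions}

It remains to examine the phase transitions at $q\geq1$. A self-similar measure is exact dimensional \cite{FHu}, that is, its local dimension exists and equals a constant $\dim\mu$ almost everywhere. It is called \emph{homogeneous} if the maps $f_i$ share the same linear part. In the next statement the derivative from the right is due to Shmerkin and Solomyak \cite{SS}, and the point is the derivative from the left.

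\begin{maintheorem}\label{thm:one}
If $\mu$ is a homogeneous self-similar measure on $\R^d$, then $\tau$ is differentiable at $1$ and $\tau'(1)=\dim\mu$. Hence the multifractal formalism holds on $[\dim\mu,\tau'(0^+)]$.
\end{maintheorem}

For $q>1$ the differentiability assumption in Feng's theorem cannot be dropped. Given $p\in(\frac12,1)$ and $\lambda\in(\frac12,1)$, the \emph{biased Bernoulli convolution} $\mu_{\lambda,p}$ is the self-similar measure of the maps $\lambda x$ and $\lambda x+1$ with weights $p$ and $1-p$. Set
$$T(q)=\frac{\log\big(p^q+(1-p)^q\big)}{\log\lambda}.$$

\begin{maintheorem}\label{thm:failure}
Fix $p\in(\frac12,1)$. For Lebesgue almost every $\lambda$ such that
\begin{equation}\label{eq:range}
p^p(1-p)^{1-p}<\lambda<\min\big\{p^2+(1-p)^2,\ 2^{-2/3}\big\},
\end{equation}
the $L^q$-spectrum of $\mu_{\lambda,p}$ satisfies $\tau'(q_0^+)<\tau'(q_0^-)=1$ at the unique $q_0\in(1,2)$ with $T(q_0)=q_0-1$, and
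$$\dimH E(\alpha)\leq\dimP E(\alpha)<\tau^*(\alpha)\qquad\forall\,\alpha\in\big(\tau'(q_0^+),\tau'(q_0^-)\big).$$
\end{maintheorem}

For instance, if $p=3/4$ then \eqref{eq:range} holds whenever $0.57<\lambda<0.625$. The phase transition itself is known (cf. \cite{Sh,BF21}); the assertion of interest is the strict inequality. The closest earlier work we know of is that of Jordan, Shmerkin and Solomyak \cite{JSS}, who estimated the level sets of typical biased Bernoulli convolutions.

\begin{remark}
We do not decide whether the $L^q$-spectrum of a self-conformal measure can have a phase transition in $(0,1)$. Theorem~\ref{thm:formalism} holds in either case. Nor do we decide whether a non-homogeneous self-similar measure can have one at $q=1$, and the interior of the corresponding interval is not covered by our results.
\end{remark}

\section{Blocks and pressure: Proof of Theorem~\ref{thm:vp}}

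\subsection{Preliminary estimates}

The lengths of the words in $W_t$ are comparable to $t$, so $\#W_t\leq e^{Ct}$ for some constant $C$. By weak conformality and the uniform continuity of $\chi$, there is a non-negative function $\Delta(t)=o(t)$ such that, for $w\in W_t$, $\omega\in[w]$ and $x,y\in K$,
\begin{equation}\label{eq:geometry}
\begin{gathered}
t\leq S_{|w|}\chi(\omega)\leq t+\Delta(t),\qquad \diam K_w\leq e^{-t+\Delta(t)},\\
|f_w(x)-f_w(y)|\geq e^{-t-\Delta(t)}\,|x-y|.
\end{gathered}
\end{equation}
We put $\rho_t=(\sqrt d+2e^{\Delta(t)})\,e^{-t}=e^{-t+o(t)}$. To each word we attach the measure
$$\nu_w=\frac1{\chi(w)}\sum_{j=0}^{|w|-1}\delta_{\sigma^j\bar w}\ \in\ \cM.$$
For a fixed $\varphi\in C(\Sigma)$, uniform continuity and \eqref{eq:geometry} give
\begin{equation}\label{eq:birkhoff}
S_{|w|}\varphi(\omega)=\varphi(w)+o(t)=t\int\varphi\,d\nu_w+o(t)
\end{equation}
uniformly in $w\in W_t$ and $\omega\in[w]$. We metrize $\cM$ with the norm $\|\nu\|=\sum_j2^{-j}|\int\varphi_j\,d\nu|$, where $(\varphi_j)$ is dense in the unit ball of $C(\Sigma)$, and we give $\R^2\times\cM$ the maximum of the three coordinate distances.

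\begin{definition}
A \emph{block of scale $t$} is a set $V\subset W_t$ made of $N\geq1$ groups with $M\geq1$ words each, such that:
\begin{enumerate}
\item[(B$_1$)] the $i$th group is contained in $W_t(Q_i)$, where $Q_1,\dots,Q_N\in\cQ_t$ are distinct;
\item[(B$_2$)] $\dist(K_w,K_{w'})\geq e^{-t}$ if $w$ and $w'$ belong to different groups.
\end{enumerate}
The block is an \emph{$\vep$-model} of $(s,u,\nu)\in[0,+\infty)^2\times\cM$ if
$$t\geq\frac1\vep,\qquad\Big|\frac{\log N}t-s\Big|\leq\vep,\qquad\Big|\frac{\log M}t-u\Big|\leq\vep,\qquad\|\nu_w-\nu\|\leq\vep\quad\forall\,w\in V.$$
We denote by $\cL$ the set of triples which have an $\vep$-model for every $\vep>0$, and by $\cC$ the closed convex hull of $\cL$.
\end{definition}

Both $\cL$ and $\cC$ are closed subsets of $[0,C]^2\times\cM$, hence compact. Nothing is required of the relative position of the sets $K_w$ within a group.

\begin{proposition}\label{prop:support}
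For every $q\in[0,1]$ and $\varphi\in C(\Sigma)$,
$$P_q(\varphi)=\max_{(s,u,\nu)\,\in\,\cL}\Big\{s+qu+\int\varphi\,d\nu\Big\}=\max_{(s,u,\nu)\,\in\,\cC}\Big\{s+qu+\int\varphi\,d\nu\Big\}.$$
\end{proposition}

\begin{proof}
The expression in braces is continuous and affine, so only the first equality needs a proof. By (B$_1$), every block satisfies $Z_t(q,\varphi)\geq NM^q\min_{w\in V}e^{\varphi(w)}$. Applying this to $\vep$-models of $(s,u,\nu)\in\cL$, using \eqref{eq:birkhoff} and letting $\vep\to0$, we get $P_q(\varphi)\geq s+qu+\int\varphi\,d\nu$.

Conversely, fix $\vep>0$. Partition $\cM$ into finitely many non-empty sets $\cM_j$ of diameter at most $\vep$, on each of which $\int\varphi\,d\nu$ varies by at most $\vep$, and pick $\nu_j\in\cM_j$. Let $n_j(Q)$ be the number of $w\in W_t(Q)$ with $\nu_w\in\cM_j$. By \eqref{eq:birkhoff} and the subadditivity of $y\mapsto y^q$ (or of the maximum, if $q=0$),
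$$Z_t(q,\varphi)\leq\sum_{(j,Q)\colon\, n_j(Q)\geq1}n_j(Q)^q\ e^{t(\int\varphi\,d\nu_j+\vep)+o(t)}.$$
Let $R=\lceil2e^{\Delta(t)}\rceil+2$. Sort the pairs $(j,Q)$ in this sum according to three data: the index $j$, the largest power of two $M\leq n_j(Q)$, and the residue modulo $R$ of the integer vector which labels $Q$ in the grid. There are $e^{o(t)}$ classes. So one of them, containing $N$ cubes say, satisfies
$$Z_t(q,\varphi)\leq NM^q\,e^{t(\int\varphi\,d\nu_j+\vep)+o(t)}.$$
In each of these cubes choose $M$ words $w$ with $\nu_w\in\cM_j$. Distinct cubes of the class are at least $(R-1)e^{-t}$ apart, so \eqref{eq:geometry} gives (B$_2$) and we have a block.

Now take $t\geq1/\vep$ such that the last error term is at most $\vep t$ and $\log Z_t(q,\varphi)\geq t(P_q(\varphi)-\vep)$. The block is an $\vep$-model of $z_\vep=(\frac1t\log N,\frac1t\log M,\nu_j)$, and the expression in braces is at least $P_q(\varphi)-3\vep$ at $z_\vep$. Any accumulation point of $z_\vep$ as $\vep\to0$ belongs to $\cL$ and attains the value $P_q(\varphi)$.
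\end{proof}

\subsection{Concatenation of blocks}

Let $(V_k)_{k\in\N}$ be blocks with scales $t_k$ and parameters $N_k$, $M_k$. Their \emph{concatenation measure} $m$ is the law of the sequence $w_1w_2\cdots\in\Sigma$, where the words $w_k\in V_k$ are independent and uniformly distributed. No word in $V_k$ is a prefix of another one, and therefore
\begin{equation}\label{eq:cylinder}
m[w_1\cdots w_k]=\prod_{j=1}^k(N_jM_j)^{-1}.
\end{equation}
Write $T_k=\sum_{j\leq k}t_j$ and $T_k^+=\sum_{j\leq k}(t_j+\Delta(t_j))$.

\begin{lemma}\label{le:frostman}
If $E\subset K$ is a Borel set with $\diam E<e^{-T_k^+}$, then $\pi_*m(E)\leq(N_1\cdots N_k)^{-1}$.
\end{lemma}

\begin{proof}
We argue by induction on $k$, for all sequences of blocks at once. The case $k=0$ is trivial. Let $m'$ be the concatenation measure of $(V_k)_{k\geq2}$. Then
$$\pi_*m(E)=\frac1{N_1M_1}\sum_{w\,\in\, V_1}\pi_*m'\big(f_w^{-1}(E)\big).$$
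By (B$_2$), the words $w\in V_1$ such that $K_w$ meets $E$ lie in a single group, so at most $M_1$ terms are non-zero. By \eqref{eq:geometry}, each set $f_w^{-1}(E)\subset K$ has diameter at most $e^{t_1+\Delta(t_1)}\diam E$, and the induction hypothesis bounds its mass by $(N_2\cdots N_k)^{-1}$.
\end{proof}

\subsection{Ergodic measures}

We now prove the first equality in \eqref{eq:vp}. Fix $\nu\in\Merg$ and $\vep>0$. By the theorems of Birkhoff, Shannon-McMillan-Breiman and Egorov, there is a set $G$ with $\hat\nu(G)\geq\frac12$ such that, for all large $t$ and all $\omega\in G$, the prefix $w\in W_t$ of $\omega$ satisfies
$$\hat\nu[w]\leq e^{-t(h(\nu)-\vep)},\qquad\varphi(w)\geq t\Big(\int\varphi\,d\nu-\vep\Big),$$
and $\pi_*\hat\nu(B(\pi\omega,\rho_t))\leq e^{-t(\dim\pi\nu-\vep)}$. For $Q\in\cQ_t$, let $n(Q)$ be the number of $w\in W_t(Q)$ whose cylinder meets $G$, and let $g(Q)$ be the total $\hat\nu$-mass of these cylinders. Then $n(Q)\geq g(Q)\,e^{t(h(\nu)-\vep)}$. If $n(Q)\geq1$, all these cylinders project into one ball $B(\pi\omega,\rho_t)$ with $\omega\in G$, so $g(Q)\leq e^{-t(\dim\pi\nu-\vep)}$. As $q\leq1$, whenever $g(Q)>0$ we get
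$$n(Q)^q\geq g(Q)\,g(Q)^{q-1}e^{qt(h(\nu)-\vep)}\geq g(Q)\,e^{t(h_q(\nu)-\vep)}.$$
Summing over $Q$ gives $Z_t(q,\varphi)\geq\frac12e^{t(h_q(\nu)+\int\varphi\,d\nu-2\vep)}$. Thus $P_q(\varphi)\geq h_q(\nu)+\int\varphi\,d\nu$.

For the reverse inequality, take $(s,u,\nu)\in\cL$ and an $\vep$-model $V$ of it, of scale $t$. Let $m$ be the concatenation measure of the constant sequence $V$, and set
$$\nu'=\sum_{w\,\in\, V}\ \sum_{j=0}^{|w|-1}\sigma^j_*\big(m|_{[w]}\big),\qquad\nu_\vep=\nu'\Big/\int\chi\,d\nu'.$$
Consider the tower of height $|w_1|$ over the uniform Bernoulli shift on $V^\N$. The measure $\nu'$ is the image of its natural invariant measure by the factor map $((w_k)_k,j)\mapsto\sigma^j(w_1w_2\cdots)$, which is bounded-to-one since no word in $V$ is a prefix of another. Hence $\nu_\vep\in\Merg$ and, by Abramov's formula, $h(\nu_\vep)=\log(NM)/\int\chi\,d\nu'$. From \eqref{eq:geometry} and \eqref{eq:birkhoff} we deduce that, as $\vep\to0$,
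$$\frac1t\int\chi\,d\nu'\to1,\qquad\int\varphi\,d\nu_\vep\to\int\varphi\,d\nu,\qquad h(\nu_\vep)\to s+u.$$
Besides, $\pi_*\nu'$ is a finite linear combination of images of $\pi_*m$ by bi-Lipschitz maps $f_v$, where $v$ runs over the suffixes of the words in $V$. So Lemma~\ref{le:frostman} yields $\dim\pi\nu_\vep\geq\log N/(t+\Delta(t))$, and this bound tends to $s$. Altogether,
$$\liminf_{\vep\to0}\Big\{h_q(\nu_\vep)+\int\varphi\,d\nu_\vep\Big\}\geq s+qu+\int\varphi\,d\nu,$$
and Proposition~\ref{prop:support} completes the proof of the first equality in \eqref{eq:vp}.

\subsection{The dual entropy}

Here we follow \cite{BCMV}. The function $\fh_q$ is an infimum of continuous affine functions, so it is concave and upper semi-continuous. By the equality just proved, $\fh_q\geq h_q\geq0$ on $\Merg$. Since $\int\varphi\,d\nu$ attains its maximum over $\cM$ at an extreme point, it follows that $0\leq\fh_q\leq P_q(0)$ on all of $\cM$. By definition $\fh_q(\nu)+\int\varphi\,d\nu\leq P_q(\varphi)$, and the second equality in \eqref{eq:vp} follows, the maximum being attained by compactness.

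Finally, let $g\colon\cM\to\R$ be concave and upper semi-continuous, with $g\geq h_q$ on $\Merg$. By the Hahn-Banach theorem, $g$ is the infimum of its majorants of the form $\nu\mapsto c-\int\varphi\,d\nu$. For each such majorant, \eqref{eq:vp} gives $P_q(\varphi)\leq c$, whence $\fh_q(\nu)\leq c-\int\varphi\,d\nu$. Thus $\fh_q\leq g$, and Theorem~\ref{thm:vp} is proved.

\section{From the envelope to measures: Proof of Theorem~\ref{thm:realization}}

\subsection{A separation argument}

Fix $q\in[0,1]$ and $\nu\in\cM$. Proposition~\ref{prop:support} shows that $s+qu\leq\fh_q(\nu)$ whenever $(s,u,\nu)\in\cC$. So, to prove item (a), it suffices to show that the compact convex set
$$\cC_q=\big\{(\nu',s+qu)\colon(s,u,\nu')\in\cC\big\}$$
meets the half-line $\{\nu\}\times[\fh_q(\nu),+\infty)$. If it does not, the two sets are strictly separated by a continuous linear functional, which is bounded from below on the half-line. That is, there are $\varphi\in C(\Sigma)$ and $\gamma\geq0$ such that
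$$\max_{(\nu',y)\,\in\,\cC_q}\Big\{\int\varphi\,d\nu'+\gamma y\Big\}<\int\varphi\,d\nu+\gamma\,\fh_q(\nu).$$
This inequality survives a small increase of $\gamma$, so we may assume that $\gamma>0$. By Proposition~\ref{prop:support} it then reads $P_q(\varphi/\gamma)-\int(\varphi/\gamma)\,d\nu<\fh_q(\nu)$, which contradicts the definition of $\fh_q$.

\subsection{Construction of the measure}

Fix $z=(s,u,\nu)\in\cC$.

\begin{lemma}\label{le:schedule}
There are points $z_k\in\cL$, numbers $\delta_k\to0$ and $\delta_k$-models $V_k$ of $z_k$, with scales $t_k$, such that
$$\frac{t_{k+1}}{T_k}\to0\qquad\text{and}\qquad\frac1{T_k}\sum_{j=1}^kt_jz_j\to z.$$
\end{lemma}

\begin{proof}
For each $n$, choose a finite convex combination of points of $\cL$ within $1/n$ of $z$, and a $(1/n)$-model of each of these points. By repeating each model a suitable number of times we obtain a finite list $\mathcal R_n$ of blocks such that the average of the corresponding points, weighted by the scales, is within $2/n$ of $z$. Let $\ell_n$ be the sum of the scales in $\mathcal R_n$, and take $r_n\in\N$ with $r_n\ell_n\geq n\,\ell_{n+1}$. The sequence $(V_k)$ consists of $r_1$ copies of $\mathcal R_1$, then $r_2$ copies of $\mathcal R_2$, and so on. The total scale of any copy of $\mathcal R_{n+1}$ is at most $1/n$ times the total scale of the blocks that precede it, and both limits follow.
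\end{proof}

Let $m$ be the concatenation measure of these blocks and $Y=\{w_1w_2\cdots\colon w_k\in V_k\}$. Since $t_k\to+\infty$, we have $T_k^+/T_k\to1$. Lemma~\ref{le:schedule} also gives
$$\sum_{j\leq k}\log N_j=sT_k+o(T_k),\qquad\sum_{j\leq k}\log M_j=uT_k+o(T_k).$$
Given a large $t$, let $k$ be the largest integer such that $T_k^++1\leq t$. Then $T_k=t+o(t)$. A ball of radius $e^{-t}$ has diameter smaller than $e^{-T_k^+}$, so Lemma~\ref{le:frostman} yields \eqref{eq:R1}.

Let $\omega=w_1w_2\cdots\in Y$ and $n_k=|w_1\cdots w_k|$. By \eqref{eq:geometry} we have $S_{n_k}\chi(\omega)\leq T_k^+<t$, so the prefix of $\omega$ which belongs to $W_t$ extends $w_1\cdots w_k$. Thus \eqref{eq:R2} follows from \eqref{eq:cylinder}.

Lastly, let $\nu_j$ be the third coordinate of $z_j$. By \eqref{eq:birkhoff} and Lemma~\ref{le:schedule}, for $n_k\leq n<n_{k+1}$,
$$S_n\varphi(\omega)=\sum_{j\leq k}\Big(t_j\int\varphi\,d\nu_j+o(t_j)\Big)+O(t_{k+1})=T_k\int\varphi\,d\nu+o(T_k)$$
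uniformly on $Y$. Dividing by the same estimate for $\chi$, whose integral is $1$, we obtain \eqref{eq:R3}. Theorem~\ref{thm:realization} is proved.

\subsection{Proof of Corollary~\ref{cor:generic}}

By Theorem~\ref{thm:realization}(a), there is $(s,u,\nu)\in\cC$ with $s=\fh_0(\nu)$. The corresponding set $Y$ is contained in $G_\nu$, by \eqref{eq:R3} applied to $\varphi$ and to the constant $1$. So \eqref{eq:R1} and the mass distribution principle give $\dimH\pi(G_\nu)\geq\fh_0(\nu)$.

Now fix $\varphi\in C(\Sigma)$ and $\vep>0$. If $\omega\in G_\nu$, then for every large integer $n$ its prefix $w\in W_n$ satisfies $\varphi(w)\geq n(\int\varphi\,d\nu-\vep)$. At most $Z_n(0,\varphi)\,e^{-n(\int\varphi\,d\nu-\vep)}$ cubes of $\cQ_n$ contain the point $x_w$ of such a word. Hence $\pi(G_\nu)$ is a countable union of sets which, for all large $n$, are covered by this many balls of radius $\rho_n$. It follows that $\dimP\pi(G_\nu)\leq P_0(\varphi)-\int\varphi\,d\nu+\vep$, and it remains to take the infimum over $\varphi$ and $\vep$.

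\section{Level sets of the local dimension: Proof of Theorem~\ref{thm:formalism}}

\subsection{The $L^q$-spectrum as a pressure}

For $Q\in\cQ_t$, let $Q^*$ be the union of the cubes of $\cQ_t$ at distance at most $\rho_t$ from $Q$. It consists of $e^{o(t)}$ cubes, and each cube lies in $e^{o(t)}$ of the sets $Q^*$. Therefore, for $0<q\leq1$ and any finite measure $\xi$,
\begin{equation}\label{eq:neighbors}
\sum_{Q\in\cQ_t}\xi(Q^*)^q\leq e^{o(t)}\sum_{Q\in\cQ_t}\xi(Q)^q,
\end{equation}
where the error term does not depend on $\xi$. The measure $\mu_t=\sum_{w\in W_t}\eta[w]\,\delta_{x_w}$ satisfies $\mu_t(Q)\leq\mu(Q^*)$ and $\mu(Q)\leq\mu_t(Q^*)$. Moreover, $\eta[w]=e^{\psi(w)+o(t)}$ for $w\in W_t$. Comparing with \eqref{eq:pressure}, we conclude that $\tau(q)=-P_q(q\psi)$ for $0<q\leq1$. In particular, \eqref{eq:tau-vp} follows from Theorem~\ref{thm:vp}.

Put $\tau(0)=-P_0(0)$ and, for $z=(s,u,\nu)\in\cC$, let
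$$s(z)=s\qquad\text{and}\qquad\alpha(z)=-\int\psi\,d\nu-u.$$
Proposition~\ref{prop:support} now says that
\begin{equation}\label{eq:tau-min}
\tau(q)=\min_{z\,\in\,\cC}\big\{q\,\alpha(z)-s(z)\big\}\qquad\forall\,q\in[0,1].
\end{equation}
So $\tau$ is Lipschitz on $[0,1]$, and $\tau'(0^+)$ is finite. The next lemma is the form which the equivalence between tangent functionals and equilibrium states takes here.

\begin{lemma}\label{le:tangent}
For every $\alpha\in[\tau'(1^-),\tau'(0^+)]$ there is $z\in\cC$ with $\alpha(z)=\alpha$ and $s(z)=\tau^*(\alpha)$. Moreover, the function $g(q)=q\alpha-\tau(q)-\tau^*(\alpha)$ satisfies
\begin{equation}\label{eq:flat}
\inf_{0<q<1}\frac{g(q)}{1-q}=\inf_{0<q<1}\frac{g(q)}q=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cE_q$ be the compact convex set of minimizers in \eqref{eq:tau-min}. If $0<q<1$ and $z\in\cE_q$, then the line $y\mapsto y\,\alpha(z)-s(z)$ lies above $\tau$ on $[0,1]$ and touches it at $q$. So $\alpha(z)\in[\tau'(q^+),\tau'(q^-)]$.

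Given $q\in[0,1)$, take $q_n\downarrow q$ and $z_n\in\cE_{q_n}$. Any accumulation point $z$ of $(z_n)$ belongs to $\cE_q$ and, by concavity, $\alpha(z)=\tau'(q^+)$. In the same way, for $q\in(0,1]$ there is $z\in\cE_q$ with $\alpha(z)=\tau'(q^-)$. Since $\cE_q$ is convex, $\alpha(\cE_q)=[\tau'(q^+),\tau'(q^-)]$ for $0<q<1$, and these intervals cover $(\tau'(1^-),\tau'(0^+))$.

Thus there are $q_*\in[0,1]$ and $z\in\cE_{q_*}$ with $\alpha(z)=\alpha$, where $q_*=0$ only if $\alpha=\tau'(0^+)$, and $q_*=1$ only if $\alpha=\tau'(1^-)$. As $\tau$ is concave on $[0,+\infty)$, in each case $\tau^*(\alpha)=q_*\alpha-\tau(q_*)=s(z)$. The function $g$ is continuous and non-negative, it vanishes at $q_*$, and if $q_*\in\{0,1\}$ then so does its derivative from inside $[0,1]$. This implies \eqref{eq:flat}.
\end{proof}

\subsection{The lower bound}

Fix $\alpha\in[\tau'(1^-),\tau'(0^+)]$. Let $z=(s,u,\nu)$ be given by Lemma~\ref{le:tangent}, so that $s=\tau^*(\alpha)$, and let $m$ and $Y$ be given by Theorem~\ref{thm:realization}(b). For $x\in K$ and $n\in\N$, let $Q_n(x)$ be the cube of $\cQ_n$ that contains $x$, and set
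$$a_n(x)=-\frac1n\log\pi_*m\big(Q_n(x)\big),\qquad b_n(x)=-\frac1n\log\mu\big(B(x,\rho_n)\big).$$
At $\pi_*m$-almost every point these numbers are all finite.

\begin{lemma}\label{le:three}
For $\pi_*m$-almost every $x$ and every rational $q\in(0,1)$, as $n\to+\infty$,
\begin{align}
a_n(x)&\geq s-o(1),\label{eq:I1}\\
b_n(x)&\leq a_n(x)+\alpha-s+o(1),\label{eq:I2}\\
a_n(x)&\leq q\,b_n(x)-\tau(q)+o(1).\label{eq:I3}
\end{align}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:R1}.

If $w\in W_n$ and $[w]$ meets $Y$, then the weak Gibbs property, \eqref{eq:R3} and \eqref{eq:geometry} give $\log\eta[w]=n\int\psi\,d\nu+o(n)$, uniformly in $w$. Since $\int\psi\,d\nu+s+u=s-\alpha$, we deduce from \eqref{eq:R2} that
$$\eta[w]\geq e^{-n(\alpha-s)-o(n)}\,m[w].$$
This also holds for the remaining words of $W_n$, which have $m[w]=0$. Sum it over the words $w\in W_n$ such that $K_w$ meets $Q_n(x)$. Their cylinders cover $\pi^{-1}Q_n(x)$ and project into $B(x,\rho_n)$, and \eqref{eq:I2} follows.

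Fix $q$ and $\vep>0$, and call $Q\in\cQ_n$ bad if $\pi_*m(Q)<e^{n(\tau(q)-\vep)}\mu(Q^*)^q$. By \eqref{eq:neighbors} and the definition of $\tau$, the bad cubes have total $\pi_*m$-mass at most $e^{-n\vep/2}$ for large $n$. By the Borel-Cantelli lemma, almost every $x$ lies in only finitely many of them. As $B(x,\rho_n)\subset Q_n(x)^*$, such a point satisfies $a_n(x)\leq q\,b_n(x)-\tau(q)+\vep$ for large $n$. Letting $q$ and $\vep$ run over rational numbers, we get \eqref{eq:I3}.
\end{proof}

Fix a point $x$ as in Lemma~\ref{le:three}. Inserting \eqref{eq:I2} into \eqref{eq:I3}, we obtain
$$(1-q)\big(a_n(x)-s\big)\leq q\alpha-\tau(q)-s+o(1)=g(q)+o(1).$$
Because $q<1$, this is an upper bound for $a_n(x)$. By \eqref{eq:flat} and \eqref{eq:I1} we conclude that $a_n(x)\to s$. Then \eqref{eq:I2} gives $\limsup_nb_n(x)\leq\alpha$, while \eqref{eq:I3} gives
$$\liminf_{n\to+\infty}b_n(x)\geq\frac{s+\tau(q)}q=\alpha-\frac{g(q)}q.$$
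Using \eqref{eq:flat} again, we find that $b_n(x)\to\alpha$. Since $\rho_n=e^{-n+o(n)}$ and the mass of a ball is monotone in its radius, this means that $x\in E(\alpha)$.

Thus $\pi_*m(E(\alpha))=1$. In particular $E(\alpha)\neq\emptyset$, and \eqref{eq:R1} yields $\dimH E(\alpha)\geq s=\tau^*(\alpha)$.

\subsection{The upper bound}

This part is standard. Given $q\in(0,1)$ and $\vep>0$, the set $E(\alpha)$ is contained in the union over $n_0$ of the sets
$$\big\{x\colon\ \mu(B(x,e^{-n}))\geq e^{-n(\alpha+\vep)}\quad\forall\,n\geq n_0\big\}.$$
By \eqref{eq:neighbors}, each of them meets at most $e^{n(q(\alpha+\vep)-\tau(q))+o(n)}$ cubes of $\cQ_n$. Hence $\dimP E(\alpha)\leq q\alpha-\tau(q)=\tau^*(\alpha)+g(q)$, and \eqref{eq:flat} gives $\dimP E(\alpha)\leq\tau^*(\alpha)$.

Finally, $\tau^*(\tau'(0^+))=P_0(0)$, and $K$ is covered by $Z_t(0,0)$ balls of radius $\rho_t$. So $\dimH K\leq\dimH E(\tau'(0^+))$. Equality holds because $E(\tau'(0^+))\subset K$, and the proof of Theorem~\ref{thm:formalism} is complete.

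\section{Concentration of measure: Proof of Theorem~\ref{thm:one}}

Let $f_i(x)=Lx+c_i$, where $L$ is a linear similarity of ratio $\lambda$. Let $\eta$ be the Bernoulli measure with $\mu=\pi_*\eta$, and write $D=\dim\mu$. For $w=i_1\cdots i_n$ put $y_w=\sum_{k=1}^nL^{k-1}c_{i_k}$, and let $\xi_n$ be the law of $y_w$ under $\eta$. In this section, cubes belong to the grid of side $\lambda^n$. Since $|\pi\omega-y_{\omega|n}|=O(\lambda^n)$, one may compute $\tau(q)$ from the sums $\sum_Q\xi_n(Q)^q$.

Fix $\vep>0$. By exact dimensionality, the following holds for large $n$:
\begin{enumerate}
\item[(D$_1$)] some family of at most $\lambda^{-n(D+\vep)}$ cubes has $\xi_n$-mass at least $1/2$;
\item[(D$_2$)] every family with $\xi_n$-mass at least $1/2$ has at least $\lambda^{-n(D-\vep)}$ cubes.
\end{enumerate}
We use the concentration inequality for product measures \cite{Ma}: if $G,H\subset A^n$ are at Hamming distance at least $\theta n$, then $\eta(G)\,\eta(H)\leq e^{-\theta^2n}$.

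When $w$ and $w'$ differ in fewer than $\theta n$ places, the vector $y_w-y_{w'}$ belongs to a fixed set with at most $\sum_{j<\theta n}\binom nj(\#A)^{2j}$ elements. Given a family $\cF$ of cubes, let $\cF^+$ be the family of cubes that meet a translate of a member of $\cF$ by one of these vectors. For $\theta=\theta(\vep)>0$ small and $n$ large we then have
\begin{equation}\label{eq:blow}
\#\cF^+\leq\lambda^{-\vep n}\,\#\cF\qquad\text{and}\qquad\xi_n\big({\textstyle\bigcup}\cF\big)\,\Big(1-\xi_n\big({\textstyle\bigcup}\cF^+\big)\Big)\leq e^{-\theta^2n}.
\end{equation}

Apply \eqref{eq:blow} to the family in (D$_1$). The mass outside $\cF^+$ is at most $2e^{-\theta^2n}$, and it is spread over at most $(\#A)^n$ cubes. So, for $q<1$, H\"older's inequality gives
$$\sum_Q\xi_n(Q)^q\leq\lambda^{-n(D+2\vep)(1-q)}+(\#A)^{n(1-q)}\big(2e^{-\theta^2n}\big)^q.$$
If $q$ is close to $1$ the last term tends to zero. As $\tau(1)=0$, it follows that $\tau'(1^-)\leq D+2\vep$.

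Now let $\cF$ be the family of cubes with $\xi_n(Q)\geq\lambda^{n(D-3\vep)}$. Then $\#\cF^+\leq\lambda^{-n(D-2\vep)}$, so $\cF^+$ has mass smaller than $1/2$ by (D$_2$), and $\cF$ has mass at most $2e^{-\theta^2n}$ by \eqref{eq:blow}. Hence, for $q>1$,
$$\sum_Q\xi_n(Q)^q\leq\lambda^{n(D-3\vep)(q-1)}+2e^{-\theta^2n}.$$
If $q$ is close to $1$ the first term dominates, so $\tau'(1^+)\geq D-3\vep$. Since $\tau'(1^+)\leq\tau'(1^-)$ and $\vep$ is arbitrary, $\tau'(1)=D$. The last assertion of Theorem~\ref{thm:one} follows from Theorem~\ref{thm:formalism}.

\section{Biased Bernoulli convolutions: Proof of Theorem~\ref{thm:failure}}

Let $\eta$ be the Bernoulli measure on $\Sigma=\{0,1\}^\N$ with weights $(p,1-p)$, and let $\pi_\lambda(\omega)=\sum_{k\geq1}\omega_k\lambda^{k-1}$, so that $\mu=\mu_{\lambda,p}=(\pi_\lambda)_*\eta$. Write
$$\Lambda(q)=-\log\big(p^q+(1-p)^q\big)=T(q)\log(1/\lambda).$$
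The function $T$ is strictly concave and increasing, and $T(1)=0$. Condition \eqref{eq:range} ensures that $T'(1)>1$ and $T(2)<1$. So there is a unique $q_0\in(1,2)$ with $T(q_0)=q_0-1$, and $0<T'(q_0)<1$.

The formalism fails because a point of $E(\alpha)$ can have no heavy cylinder close to it at any scale. Once the heavy cylinders are discarded, the second moment is smaller than $\tau$ would suggest.

\subsection{A moment estimate}

We use Solomyak's transversality property \cite{So}, in the form given in \cite{PS96}: there is $C_0\geq1$ such that every series $v(\lambda)=1+\sum_{j\geq1}v_j\lambda^j$ with $v_j\in\{-1,0,1\}$ satisfies
\begin{equation}\label{eq:transversality}
\operatorname{Leb}\big\{\lambda\in[\tfrac12,2^{-2/3}]\colon\ |v(\lambda)|\leq r\big\}\leq C_0\,r\qquad\forall\,r>0.
\end{equation}
The next lemma is a truncated version of the moment estimates of Peres and Solomyak \cite{PS98}.

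\begin{lemma}\label{le:moment}
Let $1<q\leq2$. Let $(F_n)_{n\in\N}$ be Borel subsets of $\Sigma$ and $B,\theta$ be constants such that
$$\int_{F_n}\eta[\omega|k]^{q-1}\,d\eta(\omega)\leq Be^{-\theta k}\qquad\forall\,0\leq k\leq n.$$
Set $J_n(\lambda)=\sum_I\eta(F_n\cap\pi_\lambda^{-1}I)^q$, where $I$ runs over the grid of intervals of length $\lambda^n$. Then, for almost every $\lambda\in[\frac12,2^{-2/3}]$,
$$\limsup_{n\to+\infty}\frac1n\log J_n(\lambda)\leq\max\big\{(q-1)\log\lambda,\ -\theta\big\}.$$
\end{lemma}

\begin{proof}
Let $U_n(\omega,\lambda)=\eta\{\omega'\colon|\pi_\lambda\omega-\pi_\lambda\omega'|\leq\lambda^n\}$. Then $J_n(\lambda)\leq\int_{F_n}U_n(\omega,\lambda)^{q-1}d\eta(\omega)$. If the longest common prefix of $\omega$ and $\omega'$ has length $k$, then $\pi_\lambda\omega-\pi_\lambda\omega'=\pm\lambda^kv(\lambda)$ with $v$ as above. So, for a rational $\lambda_1\in(\frac12,2^{-2/3})$, Fubini's theorem and \eqref{eq:transversality} give
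$$\int_{1/2}^{\lambda_1}U_n(\omega,\lambda)\,d\lambda\leq C_0\sum_{k=0}^n\lambda_1^{n-k}\,\eta[\omega|k],$$
where the term $k=n$ accounts for all $\omega'\in[\omega|n]$. The function $y\mapsto y^{q-1}$ is concave and subadditive, and therefore
$$\int_{1/2}^{\lambda_1}J_n(\lambda)\,d\lambda\leq C_0B\sum_{k=0}^n\lambda_1^{(n-k)(q-1)}e^{-\theta k}\leq C_0B\,(n+1)\max\big\{\lambda_1^{q-1},e^{-\theta}\big\}^n.$$
By the Borel-Cantelli lemma, the upper limit in the statement is at most $\max\{(q-1)\log\lambda_1,-\theta\}$ for almost every $\lambda\leq\lambda_1$. It remains to let $\lambda_1$ decrease to $\lambda$.
\end{proof}

We apply the lemma to the following countably many data, none of which depends on $\lambda$.
\begin{enumerate}
\item[(F$_1$)] A rational $q\in(1,2]$, with $F_n=\Sigma$ and $\theta=\Lambda(q)$.
\item[(F$_2$)] The exponent $q=2$, with
$$F_n=\big\{\omega\colon\ \eta[\omega|k]\leq Re^{-ak}\quad\forall\,0\leq k\leq n\big\}\qquad\text{and}\qquad\theta=a(2-y)+\Lambda(y),$$
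where $R\in\N$, and $a>0$ and $y\in(1,2)$ are rational.
\end{enumerate}
The hypothesis of the lemma holds in the second case because $\eta[\omega|k]\leq(Re^{-ak})^{2-y}\,\eta[\omega|k]^{y-1}$ on $F_n$. From now on, $\lambda$ satisfies \eqref{eq:range} and lies outside all the resulting null sets. Note that $\pi_\lambda[\omega|k]$ has diameter $\lambda^k/(1-\lambda)<3\lambda^k$.

\subsection{The phase transition}

By (F$_1$) and continuity, $\tau(q)\geq\min\{q-1,T(q)\}$ on $[1,2]$. The reverse inequality holds for every $\lambda$. Indeed, $\tau(q)\leq q-1$ by H\"older's inequality. Also $\tau(q)\leq T(q)$, because each cylinder of length $n$ projects into four adjacent intervals of the grid and $y\mapsto y^q$ is superadditive. Hence $\tau'(q_0^-)=1$ and $\tau'(q_0^+)=T'(q_0)<1$. By concavity,
\begin{equation}\label{eq:linear}
\tau^*(\alpha)=q_0\alpha-T(q_0)=1-q_0(1-\alpha)\qquad\forall\,\alpha\in[T'(q_0),1].
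\end{equation}

\subsection{The level sets}

Fix $\alpha\in(T'(q_0),1)$, $\vep>0$ and rational numbers $0<a<\alpha\log(1/\lambda)$ and $y\in(1,2)$. The set $E(\alpha)$ is contained in the union over $R\in\N$ of the sets $E_R$ of points $x$ such that
$$R^{-1}\lambda^{n(\alpha+\vep)}\leq\mu\big(B(x,\lambda^n)\big)\leq\mu\big(B(x,4\lambda^n)\big)\leq Re^{-an}\qquad\forall\,n\geq0.$$
Let $x\in E_R$ and $\pi_\lambda\omega\in B(x,\lambda^n)$. For $k\leq n$, the cylinder $[\omega|k]$ projects into $B(x,4\lambda^k)$, and so $\eta[\omega|k]\leq Re^{-ak}$. Thus $\pi_\lambda^{-1}B(x,\lambda^n)$ is contained in the set $F_n$ of (F$_2$). Consequently, one of the at most three grid intervals $I$ that meet $B(x,\lambda^n)$ satisfies
$$\eta\big(F_n\cap\pi_\lambda^{-1}I\big)\geq(3R)^{-1}\lambda^{n(\alpha+\vep)}.$$
There are at most $9R^2\lambda^{-2n(\alpha+\vep)}J_n(\lambda)$ such intervals. By Lemma~\ref{le:moment}, a non-empty $E_R$ has upper box dimension at most
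$$2(\alpha+\vep)-\min\Big\{1,\ \frac{a(2-y)}{\log(1/\lambda)}+T(y)\Big\}.$$
Letting $\vep\to0$ and $a\to\alpha\log(1/\lambda)$, we arrive at
$$\dimP E(\alpha)\leq\max\big\{1-2(1-\alpha),\ y\alpha-T(y)\big\}.$$
The first entry is smaller than $\tau^*(\alpha)$ by \eqref{eq:linear}, because $q_0<2$ and $\alpha<1$. The second entry, as a function of $y$, takes the value $\tau^*(\alpha)$ at $y=q_0$, where its derivative $\alpha-T'(q_0)$ is positive. So it is also smaller than $\tau^*(\alpha)$ when $y$ is a rational number slightly below $q_0$. This proves Theorem~\ref{thm:failure}.

\end{document}
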